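# Stabilisation of weighted orbital integrals on twisted spaces: local fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

## Introduction

We use the notation of Waldspurger's articles [I], [II] and [III]. Let $F$ be a non-archimedean local field, $(G,\tilde G,\mathbf a)$ a triple as in [II] 1.1, $\omega$ the character attached to $\mathbf a$, and $\tilde M$ a Levi space of $\tilde G$. Haar measures are fixed and left out of the notation. Consider four assertions.

**(A)** *For every relevant endoscopic datum $\mathbf G'$, every $f\in C_c^\infty(\tilde G(F))$ has a transfer $f^{\mathbf G'}$.*

**(B)** *If the triple is quasi-split with inner torsion, the distribution $S_{\tilde M}^{\tilde G}(\boldsymbol\delta,B,\cdot)$ is stable for every $\boldsymbol\delta\in D^{st}_{geom}(\tilde M(F))$.*

**(C)** *For every elliptic relevant datum $\mathbf M'=(M',\mathcal M',\tilde\zeta)$ of $\tilde M$, every $\boldsymbol\delta\in D^{st}_{geom}(\mathbf M')$ and every $f$,*
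$$\sum_{\tilde s\in\tilde\zeta Z(\hat M)^{\Gamma_F,\hat\theta}/Z(\hat G)^{\Gamma_F,\hat\theta}} i_{\tilde M'}(\tilde G,\tilde G'(\tilde s))\,S_{\mathbf M'}^{\mathbf G'(\tilde s)}(\boldsymbol\delta,B^{\tilde G},f^{\mathbf G'(\tilde s)})=I_{\tilde M}^{\tilde G}(\mathrm{transfer}(\boldsymbol\delta),f).$$

**(D)** *These distributions $\mathrm{transfer}(\boldsymbol\delta)$ span $D_{geom}(\tilde M(F),\omega)$.*

Together, (C) and (D) say that $I_{\tilde M}^{\tilde G,\mathcal E}(\boldsymbol\gamma,f)$ is defined for every $\boldsymbol\gamma$, singular or not, and equals $I_{\tilde M}^{\tilde G}(\boldsymbol\gamma,f)$.

In characteristic zero, (A) is due to Ngô and Waldspurger, and (D) is proved in [I]. The article [III] deduces (B) from Arthur's work, and its main theorem reduces (C) to the strongly regular case. Moeglin and Waldspurger settle that case in [MW]. These proofs of (B) and (C) assume the weighted fundamental lemma, now proved by Halleck-Dubé in the preprint [HD], following Chaudouard and Laumon. Thus (A)–(D) hold over every finite extension of $\mathbb Q_p$, and we take this as given.

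Our purpose is to remove the hypothesis of characteristic zero. From now on $F$ has characteristic $p>0$. Let $\mathcal W$ be the finite group of automorphisms of $X_*(T^*)$ generated by the Weyl group $W$, the Galois action and $\theta^*$. Consider the hypothesis

**(H)** *$p$ is odd and does not divide $|\mathcal W|$.*

It holds as soon as $p>r+1$, where $r=\dim T^*\geq1$, because $GL_r(\mathbb Z)$ then has no element of order $p$.

**Theorem 1.** *Under (H), the assertions (A), (B), (C) and (D) hold over $F$. In particular*
$$I_{\tilde M}^{\tilde G,\mathcal E}(\boldsymbol\gamma,f)=I_{\tilde M}^{\tilde G}(\boldsymbol\gamma,f)$$
*for all $\boldsymbol\gamma\in D_{geom}(\tilde M(F),\omega)$ and all $f\in C_c^\infty(\tilde G(F))$.*

The objects are defined by the formulas of [I] and [II], and their existence is part of the statement. We make two conventions. The values of $B$ are units at $p$, as those of $B^{\tilde G}$ are. The limit $a\to1$ that defines a singular weighted integral is taken in sectors (5.2).

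For small $p$ we obtain the identity on the regular set.

**Theorem 2.** *Let $p$ be arbitrary, $G$ any connected reductive group over $F$, $\tilde G=G$ and $\mathbf a=1$. Then (A), (B) and (C) hold when $\boldsymbol\delta$ and the test functions have strongly $G$-regular support.*

Theorem 1 itself does not extend to all $p$: assertion (D) is false for $SL_p$ (6.2). So the bound $p>r+1$ is sharp. When (H) fails, we do not prove (A)–(C) beyond Theorem 2.

Here is the method. We view $F$ as a limit of $p$-adic fields $F_i$ and show that each term over $F$ equals the corresponding term over $F_i$ for large $i$. The difficulty is uniformity. The transfer over $F_i$ might have unbounded level, and the limits $a\to1$ and $i\to\infty$ must be exchanged. Near each semisimple class we construct a contraction, under which the functions that occur satisfy a linear recurrence. Neither the recurrence nor its domain of validity depends on $i$. Run forwards, it carries identities from $F$ to $F_i$. Run backwards, it enlarges the uncontrolled neighbourhoods given by the theory over $F_i$ to a fixed one.

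Close fields go back to Krasner, Deligne [D] and Kazhdan [K]. The family indexed by $\mathbb N\cup\{\infty\}$ is Li-Huerta's [LH]. Bartling and Ito [BI] use such families for the fundamental lemma, and prove that unramified transfer factors are locally constant in them. Motivic integration gives the transfer of the weighted fundamental lemma between characteristics [CHL], and ordinary smooth transfer for sufficiently large $p$ [GH]. Unipotent weighted integrals in large characteristic are studied in [U]. To my knowledge, (B) and (C) are new in positive characteristic. For us (A) is a step in the proof, needed in twisted form and uniformly in $i$.

Section 1 sets up the family and Section 2 treats weighted characters. Section 3 constructs the contraction, which Section 4 applies to transfer. Section 5 proves Theorem 1, and Section 6 deals with small $p$.

## 1. A family of local fields

### 1.1 The ring $R$

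Write $F=F_\infty=\mathbb F_q((\varpi))$. Let $\mathbb Q_q/\mathbb Q_p$ be unramified with residue field $\mathbb F_q$, and put $F_i=\mathbb Q_q(\varpi_i)$ with $\varpi_i^i=p$. Teichmüller expansions identify $\bigsqcup_{i\le\infty}F_i$ with $(\mathbb N\cup\{\infty\})\times F$. The field operations and the absolute value are continuous for the product topology.

Let $R$ be the ring of germs at $\infty$ of continuous sections $x=(x_i)$. It is a henselian local $\mathbb Z_p$-algebra with residue field $F$. We write $\varpi$ for $(\varpi_i)$. The expression "$i\gg0$" means "for $i$ in a neighbourhood of $\infty$", with $\infty$ included.

An affine $R$-scheme $X$ of finite presentation gives a locally compact space $\underline X=\bigsqcup_{i\gg0}X(F_i)$, and $X(R)$ is the set of convergent sequences. By Hensel's lemma, smooth morphisms give open maps and étale morphisms give local homeomorphisms. "Bounded" means relatively compact. We may always pass to a subsequence of the $F_i$, and so turn a bounded sequence into an $R$-point.

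A compact subset of $\underline X$ that misses $X(F)$ misses $X(F_i)$ for $i\gg0$. Every $f\in C_c^\infty(X(F))$ extends to a locally constant compactly supported function on $\underline X$, and its restrictions $f_i$ are therefore well defined for $i\gg0$. We call them the *spread* of $f$. Compact open subsets and subgroups spread in the same way.

An identity between finitely many functions, built from sums, products, translations by $R$-points and proper pull-backs, persists for $i\gg0$. We normalise Haar measures on smooth groups by $\mathrm{vol}(J_i)=\mathrm{vol}(J)$ for a compact open subgroup $J$. Integration over a group then commutes with spreading, since it reduces to a finite sum over cosets.

A function on an open subset of $\underline X$ is *stationary* if it is constant near each point of the fibre at $\infty$. For smooth $X$, it suffices that $\Phi(x_i)=\Phi(x_\infty)$ for $i\gg0$, for each $R$-point $x$. Multiplication by a stationary function commutes with spreading.

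### 1.2 Duality for tori

A finite Galois extension $E/F$ lifts to a finite étale algebra $R_E$, whose fibres are Galois extensions $E_i/F_i$. Deligne [D] gives isomorphisms $W_F/I_F^i\simeq W_{F_i}/I_{F_i}^i$, in the upper numbering. For $i\gg0$ they match $E$ with $E_i$, and they respect reciprocity modulo any fixed congruence subgroup of $E^\times$. We use them to transport objects on the dual side.

**Lemma.** *Let $T\to U$ be a morphism of $R$-tori, $\hat z\in H^{1,0}(W_F;\hat U\to\hat T)$, and $z$ a hypercocycle of $\mathrm{Gal}(E/F)$ in $T(R_E)\to U(R_E)$. Then $\langle z_i,\hat z\rangle=\langle z_\infty,\hat z\rangle$ for $i\gg0$.*

Proof. Enlarge $E$ so that it splits the tori. The product is defined in [KS] A.3 using only class field theory. An explicit formula identifies $H^{1,0}(E/F;T\to U)$ with a group of homology classes of $W_{E/F}$ in $X_*(T)\to X_*(U)$, on which one evaluates $\hat z$. By Deligne's theorem, we may present the groups $W_{E_i/F_i}$ by a convergent sequence of fundamental 2-cocycles.

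Write $z_\infty$ as the image of a cycle times a coboundary. Lift to $R_E$ the finitely many elements of $E^\times$ and $T(E)$ that occur. The cycle condition involves only the Galois group, so we obtain cycles over the $F_i$. Their images converge, and their products with $\hat z$ are eventually constant. We are reduced to $z_\infty=1$.

By Hensel's lemma, $z$ is then cohomologous to $(1,N_{E/F}u)$ with $u\in U(R_E)$ and $u_\infty=1$. The product is the value at $u_i$ of the character of $U(E_i)$ given by restricting $\hat z$ to $E_i^\times$. Its conductor is bounded, so this value is $1$ for $i\gg0$. $\square$

### 1.3 Reductive groups

Reductive groups, their automorphisms and their subtori lift from $F$ to $R$ (SGA 3, XI and XXIV). We thus lift $(G,\tilde G)$ and its Levi spaces, keeping the notation, and we transport $\mathbf a$. Root data and Galois actions do not depend on $i\gg0$. Through a $z$-extension, $\omega$ comes from a character of a torus. It is therefore stationary by Lemma 1.2.

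Let $H$ be a reductive $R$-group, $A_0$ a lift of a maximal split torus of $H_F$, and $M_0$ its centraliser. Let $K\subset H(F)$ be a special maximal compact subgroup in good position relative to $M_0$.

**Lemma.** *(i) For $i\gg0$, $A_0$ is maximal split over $F_i$, $K_i$ is special and in good position, and $H_{M_0}(M_0(F_i))$ does not depend on $i$.*

*(ii) Suppose that $E/F$ is tame, or that $H$ is a torus. If $g_i\in H(E_i)$ and the $g_i^{-1}\sigma(g_i)$, for $\sigma\in\mathrm{Gal}(E/F)$, are bounded, then $h_ig_i$ is bounded for suitable $h_i\in H(F_i)$.*

Proof. Schemes of parabolic subgroups are projective. So a proper parabolic subgroup of $M_0$ over infinitely many $F_i$ would give one over $F$. Hence $A_0$ remains maximal split.

Choose a maximal torus $T\subset M_0$ containing a maximal $F^{nr}$-split torus. This means that inertia preserves a Borel subgroup containing $T$, so it remains true over $F_i$. A pinning over a splitting extension $R_{E'}$ identifies the enlarged apartments of $T$ over the $E'_i$ with $X_*(T)\otimes\mathbb R$. Each Galois element, and each $R_{E'}$-point of the normaliser, acts there independently of $i\gg0$. The Galois-fixed part is the apartment of $A_0$. Let $x$ be a point of it with stabiliser $K$.

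In a faithful representation of the Chevalley group, the stabiliser of $x$ is cut out by lower bounds on the valuations of the entries, and these bounds depend only on $x$. So the stabiliser in $H(F_i)$ is $K_i$. By the Cartan decomposition of the split group, a sequence is bounded exactly when it moves $x$ a bounded distance.

The point $x$ is special when each element of the relative Weyl group has a rational representative in $H_{SC}$ fixing $x$, and such representatives lift to $R$. Finally, a sequence in $\underline{M_0}$ on which $H_{M_0}$ is constant is bounded, so it has a limit point. This proves (i).

In (ii), the Galois orbit of $g_ix$ has bounded diameter. Its circumcentre is Galois-fixed, so it lies in the building over $F_i$ (Rousseau's theorem, see [Pra]; this is clear for a torus). It is thus at bounded distance from $H(F_i)x$. $\square$

It follows that the functions $H_P$ and Arthur's weights are stationary. By the Cartan decomposition, the groups $H(F_i)$ are generated by subsets of a fixed compact set. So a stationary character that is trivial on $H(F)$ is trivial on $H(F_i)$ for $i\gg0$. In particular $\omega$ remains unitary.

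### 1.4 Homogeneous spaces

Call a smooth affine $R$-scheme $X$ with an action of $H$ a *tame homogeneous space* if $X_{R_E}=H/Z$ for some tame $E/F$, where $Z$ is smooth, $Z^0$ is reductive with a split maximal torus $S$, and $N_Z(S)/S$ is constant of order prime to $p$. We do not require $X(R)\ne\emptyset$. An example is the scheme of maximal tori of a tamely split group whose Weyl group has order prime to $p$.

**Lemma.** *(i) Let $x\in X(R)$ have stabiliser $Z_x$. If $h_i\in H(F_i)$ and $h_ix_i$ is bounded, then $h_i$ is bounded modulo $Z_x^0(F_i)$.*

*(ii) There is a finite subset of $X(R)$ which represents the $H(F_i)$-orbits in $X(F_i)$, without repetition, for all $i\gg0$.*

Proof. Put $N=N_Z(S)$, and let $x^0$ be the base point. The Galois extensions of $E$ of degree dividing $|N/S|$ are tame and finite in number, and they correspond to those of $E_i$. Let $E'$ be their compositum. By Hilbert 90, an $N$-torsor over $E_i$ or $R_E$ becomes trivial over $E_i'$ or $R_{E'}$. So a point of $X(F_i)$ or $X(R)$, together with a maximal torus of its stabiliser, is conjugate over this extension to $y=(x^0,S)$.

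(i) We may assume that $(h_ix_i)$ is an $R$-point. Over $R_{E'}$, the transporter from $x$ to this point is a finite union of cosets $bZ_x^0$. So we may assume $h_i=b_iz_i$ with $z_i\in Z_x^0(E_i')$. The elements $z_i\sigma(z_i)^{-1}=b_i^{-1}\sigma(b_i)$ are bounded. Apply Lemma 1.3(ii) to $Z_x^0$.

(ii) Let $x_i\in X(F_i)$. Choose a maximal torus of its stabiliser and write the pair as $g_iy$. The element $g_i^{-1}\sigma(g_i)$ carries $\sigma(y)$ to $y$. It therefore equals $s_{i,\sigma}n_\sigma$, with $s_{i,\sigma}\in S(E_i')$ and $n_\sigma$ in a fixed finite subset of $H(R_{E'})$.

Let the Galois group act on $X_*(S)$ through the $n_\sigma\sigma$. The valuations of the $s_{i,\sigma}$ form a cochain with bounded coboundary. By averaging, this cochain is at bounded distance from a coboundary. So, after multiplying $g_i$ on the right by an element of $S(E'_i)$, Lemma 1.3(ii) applies. Hence a fixed compact subset of $\underline X$ meets all orbits for large finite $i$. For $i\gg0$ it is covered by finitely many of the open sets $\underline H\cdot x$, with $x\in X(R)$.

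By (i), two $R$-points that are conjugate over infinitely many $F_i$ are conjugate over $F$. By Hensel's lemma they are then conjugate for all $i\gg0$. This removes repetitions, and shows that the list is complete at $\infty$. $\square$

By (i) and 1.3, the index $[Z_x(F_i):Z_x^0(F_i)]$ does not depend on $i\gg0$. Neither does the triviality of a given stationary character on $Z_x(F_i)$.

## 2. Weighted characters

### 2.1 Hecke algebras

Fix $K\subset G(F)$ as in 1.3. Let $J\subset K$ be a sufficiently deep Moy–Prasad subgroup, $e$ its idempotent, and $\mathcal H(J)$ its Hecke algebra. The first assertion below is a form of the isomorphism of Kazhdan and Ganapathy ([K], [Ga], [LH]). We give a proof because we need its compatibility with spreading.

**Lemma.** *For $i\gg0$ there are:*

- *an algebra isomorphism $\kappa_i:\mathcal H(J)\to\mathcal H(J_i)$;*
- *a linear bijection $\tilde\kappa_i$ between the spaces of biinvariant test functions on $\tilde G(F)$ and $\tilde G(F_i)$;*
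- *a bijection $\tilde\pi\mapsto\tilde\pi_i$ between $G$-irreducible $\omega$-representations with non-zero fixed vectors, respecting temperedness and unramified twists.*

*The spaces of fixed vectors are identified so that $\pi_i\circ\kappa_i=\pi$ and $\tilde\pi_i\circ\tilde\kappa_i=\tilde\pi$. For given $h$ and $f$, we have $\kappa_i(h)=h_i$ and $\tilde\kappa_i(f)=f_i$ for $i\gg0$.*

Proof. Choose finitely many $m_j\in M_0(F)$ generating the dominant monoid modulo $M_0\cap K$. The Iwahori factorisation of $J$, and the way each $m_j$ contracts its factors, persist for $i\gg0$. So $eme\cdot em'e=emm'e$ for all words $m,m'$ in the $m_j$. By Lemma 1.3(i) and the Cartan decomposition, the $em_je$ and the $ek$, for $k\in K/J$, generate $\mathcal H(J_i)$.

The algebra $\mathcal H(J)$ is finite over a finitely generated centre [BD], hence finitely presented. Spreading the relations gives a surjection $\kappa_i$, with $\kappa_i(h)=h_i$ for $i\gg0$. On generators one sees that it commutes with the involution $*$ and with unramified twists.

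It sends each $ege$ to some $eg'e$ with the same Cartan component, and so preserves $h\mapsto h(1)$. Since $(h*h^*)(1)>0$ for $h\neq0$, it is injective. Corresponding matrix coefficients take the same values at $g$ and $g'$. So Harish-Chandra's weak inequality, and with it temperedness, is preserved.

Fix $\gamma_0\in\tilde G(R)$, put $\vartheta=ad_{\gamma_0}$, and choose a deeper $J'\subset J\cap\vartheta^{-1}J$. For $i\gg0$, the isomorphism of level $J'$ extends $\kappa_i$ and commutes with the homomorphism
$$\mathcal H(J)\to\mathcal H(J'),\qquad h\mapsto\omega\cdot(h\circ\vartheta),$$
again by a check on generators.

Extending an irreducible $(\pi,V)$ to $\tilde\pi$ amounts to giving an isomorphism $A=\tilde\pi(\gamma_0):V^{\vartheta^{-1}J}\to V^J$ that intertwines $\pi(\omega\cdot(h\circ\vartheta))$ with $\pi(h)$. Such data therefore correspond. Finally $\tilde\pi(f)=A\pi(f^0)$, where $f^0(g)=\omega(g)f(\gamma_0g)$ runs through $e_{\vartheta^{-1}J}\mathcal H(J')e$. This defines $\tilde\kappa_i$. $\square$

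### 2.2 The map $\phi_{\tilde M}$

The weighted character $J_{\tilde M}^{\tilde G}(\tilde\pi,f)$ of [W2] is built from $\mathrm{Ind}_{\tilde P}^{\tilde G}(\tilde\pi,f)$, the intertwining operators $J_{Q|P}(\pi_\lambda)$, and the $\mu$-functions they determine. These exist in every characteristic [W1]. Let $J_{\tilde M}^{\tilde G}(\tilde\pi,X,f)$ be its Fourier coefficient at $X\in\tilde{\mathcal A}_{\tilde M,F}$.

We say that $\varphi\in C_c^\infty(\tilde M(F))$ *represents $\phi_{\tilde M}(f)$ at $X$* if $\mathrm{tr}\,\tilde\pi(\varphi)=J_{\tilde M}^{\tilde G}(\tilde\pi,X,f)$ for every tempered $M$-irreducible $\tilde\pi$.

**Proposition.** *Such a $\varphi$ exists. For any such $\varphi$, the function $\varphi_i$ represents $\phi_{\tilde M}(f_i)$ at $X$ for $i\gg0$.*

Proof. Choose $J$ so that $f$ is $J$-biinvariant, and apply Lemma 2.1 to $\tilde M$ and $J_M=J\cap M$. Representations without $J_M$-fixed vectors have zero weighted character at $f$, and the same holds over $F_i$.

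For the others, the $J$-fixed vectors of the induced representation are the $(K\cap P)$-equivariant functions $K/J\to V^{J_M}$. This space does not depend on $i\gg0$. The function $f$ acts on it by a finite matrix $(\tilde\pi_\lambda(f_{k,k'}))$, where $f_{k,k'}$ is a constant multiple of
$$\gamma\mapsto\delta_{\tilde P}(\gamma)^{1/2}\int_{U_P(F)}f(k^{-1}\gamma uk')\,du.$$
This construction commutes with spreading. So $f$ and $f_i$ act by the same operator for $i\gg0$, uniformly in $\tilde\pi$ and $\lambda$. The same holds for the generators of $\mathcal H(J)$.

For generic $\lambda\in\mathcal A_{M,\mathbb C}^*$ the induced representations are irreducible ([W1] IV.3). So $J_{Q|P}(\pi_\lambda)$ and $J_{Q|P}(\pi_{i,\lambda})$ are proportional on the fixed vectors. Apply them to the vector supported on $PJ$ with value $v$ at $1$, and evaluate at $1$. Both give $\mathrm{vol}(J\cap U_Q\cap U_{\bar P})\,v$. The operators are therefore equal as rational functions of $\lambda$. Hence, for $i\gg0$ and all tempered $\tilde\pi$ with $J_M$-fixed vectors, the weighted character over $F$ is defined and
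$$(1)\qquad J_{\tilde M}^{\tilde G}(\tilde\pi,f)=J_{\tilde M}^{\tilde G}(\tilde\pi_i,f_i).$$

Fix one large finite $i$. By [W2] 6.4, some $\varphi'$ represents $\phi_{\tilde M}(f_i)$ at $X$. The representations generated by their $J_{M,i}$-fixed vectors form a direct factor of the smooth category ([BD] 3.9). Projecting onto it, we may assume $\varphi'=\sum a_k*e*b_k$, where $e$ is the idempotent of $J_{M,i}$, the $a_k$ are functions on $M(F_i)$, and the $b_k$ are functions on $\tilde M(F_i)$. The biinvariant function $\sum e*b_k*(\omega^{-1}a_k)*e$ has the same traces. By (1), its inverse image under $\tilde\kappa_i$ is a suitable $\varphi$.

For the last assertion, take $J$ so deep that $\varphi$ is also biinvariant, and use (1) and Lemma 2.1. $\square$

## 3. The neighbourhood of a semisimple class

### 3.1 Exact lifts

We assume (H) until the end of Section 5. Over $R_E$, for some tame $E$, the pair $(G,\tilde G)$ becomes $(\mathbb G,\mathbb G\theta)$, where $\mathbb G$ is a pinned split group over $\mathbb Z_p$ and $\theta$ preserves the pinning. Let $\mathbb T$ be the torus of the pinning, $\mathbb S=\mathbb T^{\theta,0}$ and $\mathbb T'=\mathbb T/(1-\theta)\mathbb T$. The isogeny $\mathbb S\to\mathbb T'$ has degree prime to $p$.

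Let $\mathrm{ch}:\tilde G\to\mathfrak C$ be the Steinberg map, where $\mathfrak C$ is a form of $\mathbb T'/W^\theta$. It classifies semisimple parts up to geometric conjugacy. Since $p\nmid|W^\theta|$, the points of $\mathbb T'$ above a point of $\mathfrak C(F)$ are separable. So $ad_\gamma$ has separable eigenvalues for $\gamma\in\tilde G(F)$, and the Jordan decomposition of $\gamma$ is defined over $F$.

Call $c\in\mathfrak C(R)$ *exact* if, over a tame extension, it is the image of a point $\bar\eta\in\mathbb T'(R_E)$ which is fixed by every element of $W^\theta$ that fixes $\bar\eta_\infty$. The fixed scheme of a group of order prime to $p$ acting on a smooth scheme is smooth. So every semisimple element of $\tilde G(F)$ lifts, inside a lifted twisted torus, to a point with exact image.

Let $c$ be exact. Enlarge $E$ tamely so that $\bar\eta$ comes from some $\eta\in\mathbb S(R_E)\theta$. We claim:

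(1) $Z_G(\eta)$ comes from a smooth subgroup $Z\subset\mathbb G$ over $\mathbb Z_p^{nr}$, with $Z^0$ reductive and $N_Z(\mathbb S)/\mathbb S$ constant of order prime to $p$.

Let $D$ be the smallest subgroup of the diagonalisable group $\mathbb S\times\langle\theta\rangle$ containing $\eta_\infty$, and put $Z=\mathbb G^D$. This group is smooth, with reductive identity component. In both fibres, $N_Z(\mathbb S)$ is an extension of the stabiliser of $\bar\eta_\infty$ in $W^\theta$ by $\mathbb T^\theta$.

The ideal of $Z$ is generated by weight vectors whose weight $\beta$ is non-trivial on $D$. For such $\beta$, the element $\beta(\eta)-1$ is a unit. Hence $Z_G(\eta)\subset Z$.

Conversely, let $n\in N_Z(\mathbb S)$. By exactness, $n\eta n^{-1}\eta^{-1}$ lies in the finite étale group $\mathbb S\cap(1-\theta)\mathbb T$. It is trivial at $\infty$, hence trivial. In particular the reflections of $Z$ commute with $\eta$. So the scalar by which $\eta$ acts on a root subgroup of $Z$ equals its inverse. It is $1$ at $\infty$, hence it is $1$. This proves (1).

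The class $G/Z_G(\eta)$ thus descends to a tame homogeneous space $X_c$ over $R$. Its points over $F_i$ are the semisimple elements above $c_i$.

### 3.2 The contraction

Let $\mathcal W_0\subset\mathcal W$ be generated by $W^\theta$ and the Galois action. There is a $\mathcal W_0$-invariant unimodular symmetric form $b$ on $X_*(\mathbb S)\otimes\mathbb Z_p$: take an equivariant Jordan splitting of an invariant form and rescale the blocks. By averaging, choose a $\mathcal W_0$-invariant regular function $\phi$ on $\mathbb T'$ over $\mathbb Z_p$ that has a critical point at $1$ with Hessian $b$.

Let $\eta\in X_c(R)$ and $H=G_\eta$. The form $b$ extends uniquely to an invariant non-degenerate form on $\mathfrak h$, and $\phi$ extends uniquely to a class function on $H$. Let $\ell:H\to\mathfrak h$ be its gradient. By uniqueness, $\ell$ is defined over $R$ and is $Z_G(\eta)$-equivariant.

On a maximal torus $S$, the map $\ell$ is the gradient of $\phi$, which does not depend on $H$. So $\ell(1)=0$, and $d\ell(1)$ is the identity on $\mathfrak s$. By equivariance it is the identity on $\mathfrak h$. Thus $\ell$ is a quasi-logarithm in the sense of [KV].

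For $m\ge1$, let $H_m\subset\underline H$ be the set of elements whose semisimple part is geometrically conjugate to some $s\in S$ with $|\mu(s)-1|\le q^{-m}$ for all characters $\mu$. Define $\mathfrak h_m$ similarly. These sets are open and closed, and

(1) $\ell:H_m\to\mathfrak h_m$ is a homeomorphism.

Indeed, work over $\bar F_i$ with the model $Z^0$. The two sets are the unions of the conjugates of the congruence subgroup, respectively lattice, of level $m$. Between this subgroup and this lattice, $\ell$ is an étale bijection whose inverse is an integral power series. The series is equivariant under integral points and, weight by weight, under $S$. By the Cartan decomposition it extends to an equivariant inverse. An étale geometric bijection is bijective on rational points, whence (1).

Put $\psi=\ell^{-1}\circ\varpi^2\circ\ell:H_m\to H_{m+2}$. On $S_m$ it commutes with $\mathcal W_0$. For a root $\alpha$ of $S$ in $\mathfrak g$, an integer $n$ prime to $p$ and $x\in S_m$, we have
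$$(2)\qquad \alpha(\psi x)^n-1=\varpi^2(\alpha(x)^n-1)u,\qquad |u-1|\le q^{-m}.$$
To see this, use the coordinates $\ell$. Then $\alpha^n-1$ is an integral series whose linear term $n\,d\alpha$ is non-zero modulo $p$. It vanishes on the hyperplane $d\alpha=0$, which is the fixed locus of a reflection in $W^\theta$. So it is $n\,d\alpha$ times an integral series with constant term $1$.

Let $\Omega_m\subset\underline{\tilde G}$ be the set of elements whose semisimple part is geometrically conjugate to $s\eta_i$, with $s$ as above. It is the inverse image under $\mathrm{ch}$ of an open and closed set. Together with the conditions $i\ge i_0$, these sets give a basis of neighbourhoods of $c_\infty$.

**Lemma.** *For large $m$ and $i\gg0$, the map $(\eta',x)\mapsto x\eta'$ is a homeomorphism from $\{(\eta',x):\eta'\in\underline{X_c},\ x\in(G_{\eta'})_m\}$ onto $\Omega_m$.*

Proof. For large $m$, the operator $1-ad_{x\eta}$ is invertible on $\mathfrak g/\mathfrak g_\eta$. So the map is étale. Also $G_{s\eta}\subset G_\eta$, which gives geometric surjectivity.

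For injectivity, suppose $x\eta=gx'\eta g^{-1}$. We must show $g\in Z_G(\eta)$. Take semisimple parts and modify $g$ on both sides by $G_\eta$. We may then assume that $x,x'\in S$ and that $g$ normalises $S$. Its image in $W^\theta$ moves $\bar\eta_i$ by at most $q^{-m}$, so it fixes $\bar\eta$ by exactness. Modulo $Z_G(\eta)$, we may thus assume $g\in T=Z_G(S)$. Then $(1-\theta)(g)$ lies in $S\cap(1-\theta)T$ and is close to $1$, so it equals $1$. $\square$

We extend $\psi$ to an equivariant homeomorphism $\Omega_m\to\Omega_{m+2}$ by $\psi(x\eta')=\psi(x)\eta'$. For a test function $f$, we extend $f\circ\psi$ by zero outside $\Omega_m$. This is again a test function, and the operation commutes with spreading.

### 3.3 Distributions carried by a fibre

Let $\mathcal O_i=\mathrm{ch}^{-1}(c_i)\subset\tilde G(F_i)$. Let $D_i$ be the space of $\omega$-equivariant distributions supported on $\mathcal O_i$. It is dual to a space $Q_i$ of coinvariants of $C_c^\infty(\mathcal O_i)$.

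A function with class zero in $Q_\infty$ is the sum of a function vanishing on $\mathcal O_\infty$ and of finitely many ${}^gh-\omega(g)^{-1}h$, where ${}^gh(\gamma)=h(g^{-1}\gamma g)$. Spreading this expression gives:

(1) if $f$ has class zero in $Q_\infty$, there is an $m$ such that, for $i\gg0$, every $\omega$-equivariant distribution supported in $\Omega_m$ kills $f_i$.

The prime $p$ is very good for $H=G_\eta$, and we use the following facts ([M], [Pre], [MS]).

- A rational nilpotent $N\in\mathfrak h$ has a rational associated cocharacter $\tau$, unique up to the rational points of the unipotent radical of its centraliser.
- The centraliser of $(\tau,N)$ is a reductive complement to that radical, and $[\mathfrak h,N]$ contains the positive weight spaces of $\tau$.
- Geometric orbits are separable. They have the same weighted Dynkin diagrams, dimensions and component groups as in characteristic zero.
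- Nilpotent orbital integrals converge.

The triples $(\eta',\tau,N)$ in a Galois-stable geometric class form a tame homogeneous space. Indeed, choose $(\tau,N)$ over $\mathbb Z_p^{nr}$. Its stabiliser $Z'$ in $Z$ is smooth because $[\mathfrak h(0),N]=\mathfrak h(2)$. The two fibres of $Z'$ have reductive identity components and equally many components. If $S'$ is a maximal torus of $Z'$, then $N$ is distinguished in $L=Z_H(S')$. The group $N_{Z'}(S')/S'$ is an extension of a subquotient of $N_Z(\mathbb S)/\mathbb S$ by $\pi_0(Z_L(N))$. The order of this last group involves only primes dividing $|W^L|$.

By 1.4 and 3.2, finitely many points $\gamma^j=\ell^{-1}(N^j)\eta^j\in\tilde G(R)$ represent the conjugacy classes in $\mathcal O_i$ for all $i\gg0$. Keep those whose centraliser lies in the kernel of $\omega$; this condition does not depend on $i$. Their orbital integrals $\mu_i^j$ form a basis of $D_i$. If $d_j$ is the dimension of the orbit of $N^j$, Harish-Chandra's homogeneity computation gives
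$$(2)\qquad\mu_i^j(f\circ\psi)=q^{d_j}\mu_i^j(f).$$
Here $\omega(\tau(\varpi))=1$, because $\tau$ lifts to $G_{SC}$.

**Proposition.** *For $i\gg0$ there are isomorphisms $\boldsymbol\gamma\mapsto\boldsymbol\gamma_i$ from $D_\infty$ onto $D_i$, sending $\mu_\infty^j$ to a multiple of $\mu_i^j$, such that for each $f$ we have $\boldsymbol\gamma_i(f_i)=\boldsymbol\gamma(f)$ for $i\gg0$.*

Proof. Let $\mathfrak v$ be a $\tau$-stable complement to $[\mathfrak h,N^j]$. Its weights are $\le0$. By smoothness, every point of $\bigsqcup\mathcal O_i$ near $\gamma^j_\infty$ is conjugate, by an element near $1$, to $\ell^{-1}(N^j+v)\eta^j$ with $v\in\mathfrak v$.

If $v\ne0$, the orbit of $N^j+v$ meets the transversal $N^j+\mathfrak v$ in the curve $t^2\tau(t)^{-1}(N^j+v)$. Its dimension then exceeds $d_j$.

Let $h^j$ be the characteristic function of a small neighbourhood of $\gamma_\infty^j$. We obtain $\mu_i^k(h_i^j)=0$ if $k\neq j$ and $d_k\le d_j$, and we can normalise so that $\mu_i^j(h_i^j)=1$. The $h_i^j$ therefore form a basis of $Q_i$, which identifies $Q_i$ with $Q_\infty$.

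By (1), this identification sends the class of any given $f$ to that of $f_i$ for $i\gg0$. In particular it commutes with $\psi$. By (2), $\mu_i^j$ is the only linear form of eigenvalue $q^{d_j}$ whose values on the $h_i^k$ with $d_k=d_j$ are $\delta_{jk}$. So $\mu_i^j$ corresponds to $\mu_\infty^j$. $\square$

The space $D_{geom}(\tilde G(F),\omega)$ is the sum of the $D_\infty$ over all fibres.

### 3.4 Regular orbital integrals

A *chart* at $c$ is a pair $(\eta,S)$, with $\eta\in X_c(R)$ and $S$ a maximal torus of $G_\eta$. By 1.4 and 3.2, finitely many charts suffice: for $i\gg0$, each strongly regular element of $\Omega_m$ is conjugate to some $x\eta$ with $x\in S_m$, in one of these charts.

Fix an $R$-point $x^0$ of $S_m$ with $x^0\eta$ strongly regular. Let $\gamma^1,\dots,\gamma^n\in\tilde G(R)$ represent the rational classes in its geometric class (1.4). Conjugation gives isomorphisms $\xi_k:S\to G_{\gamma^k}$ over $R$, which commute with $\psi$. Put $\eta^k=\xi_k(x^0)^{-1}\gamma^k$. Translating by $x/x^0$ gives:

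(1) for every strongly regular $x\eta$ with $x\in S_m$, the elements $\xi_k(x)\eta^k$ represent the rational classes in its geometric class.

On each torus, give the maximal compact subgroup volume $1$. By Lemma 1.3(i), this agrees with the convention of 1.1. Let $\Phi$ be the function $\gamma\mapsto I^{\tilde G}(\gamma,\omega,f_i)$ on the strongly regular part of $\underline{\tilde G}$. In the quasi-split case with inner torsion, $\Phi$ may also be $\gamma\mapsto S^{\tilde G}(\gamma,f_i)$.

**Proposition.** *(i) $\Phi$ is stationary.*

*(ii) There is a polynomial $P$ with $P(0)\ne0$ such that, for large $m$ and $i\gg0$, the operator $P(\psi^*)$ kills $x\mapsto\Phi(x\eta)$ on $S_m$ in each chart.*

*(iii) If $\Phi$ vanishes over $F$ near $c_\infty$, it vanishes on $\Omega_m$ for large $m$ and $i\gg0$.*

Proof. (i) Let $\gamma\in\tilde G(R)$ be strongly regular. By Lemmas 3.2 and 1.4(i), the function $g\mapsto f_i(g^{-1}\gamma_ig)$ is supported in $G_\gamma(F_i)C_i$ for some compact open $C$. Multiply it by $\omega(g)1_C(g)/\int_{G_\gamma}1_C(tg)\,dt$. The orbital integral becomes the integral of a spread over $G(F_i)$. The stable case follows by (1).

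(ii) Let $P_0$ be the characteristic polynomial of the automorphism $f\mapsto f\circ\psi$ of $Q_\infty$. By 3.2(2),
$$I^{\tilde G}(x\eta,\omega,f\circ\psi)=q^{\dim G_\eta-\dim S}\,I^{\tilde G}(\psi(x)\eta,\omega,f).$$
Apply 3.3(1) to $P_0(\psi^*)f$ and rescale the variable of $P_0$. The stable case follows by (1).

(iii) We argue by induction on $\dim G_\eta$. In a chart, $\Phi$ extends by continuity to the $x$ that are regular in $H=G_\eta$. For large $m$ it is invariant under $Z(H)^0_m$, because $f$ is, by Lemma 3.2 and compactness. If $H$ is a torus, we conclude by (i).

In general every $x\in S_m$ can be written $z\ell^{-1}(Y)$, with $z\in Z(H)^0_m$ and $Y\in\mathfrak s\cap\mathfrak h_{der}\cap\mathfrak h_m$. Let $d=\deg P$. The elements $y=\ell^{-1}(Y)$ with $Y\notin\mathfrak h_{m+2d}$ form a compact annulus.

For $y$ in its fibre at $\infty$, the group $G_{y\eta}$ is strictly smaller than $G_\eta$. By induction, $\Phi$ vanishes on a neighbourhood of $y\eta$ in $\underline{\tilde G}$. By compactness, $\Phi$ vanishes on the whole annulus for $i\gg0$. The recurrence (ii) carries this to every $Y\ne0$. $\square$

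Covering the support of $f$ by finitely many $\Omega_m$, we deduce:

(2) if $f$ has image zero in $I(\tilde G(F),\omega)$, respectively $SI(\tilde G(F))$, then so has $f_i$ for $i\gg0$.

By Proposition 3.3 and density in characteristic zero, every element of $D_{geom}(\tilde G(F),\omega)$ therefore factors through $I(\tilde G(F),\omega)$.

Since $P(0)\ne0$ and $\psi^k(x)\to1$, the recurrence can also be run backwards:

(3) a function that satisfies a recurrence as in (ii) on $\Omega_m\cap\tilde G(F_i)$, and vanishes near $c_i$, vanishes on that whole set.

### 3.5 Stable distributions

Suppose the triple is quasi-split with inner torsion. Let $V$ be the span of the functions $h^j$ of 3.3. Write $V=V^0\oplus V^1$, where $V^0$ consists of the functions whose stable orbital integrals vanish near $c_\infty$. Fix a large $m$, and finitely many strongly regular $R$-points of $\Omega_m$ whose stable orbital integrals separate the elements of $V^1$. We call them *test points*.

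By Proposition 3.4 and 3.4(3), the following conditions on $h\in V$ are equivalent for $i\gg0$:

- $h\in V^0$;
- $S^{\tilde G}(\cdot,h_i)$ vanishes near $c_i$;
- it vanishes on $\Omega_m$;
- it vanishes at the test points.

Every function over $F_i$ has the same class in $Q_i$ as some $h_i$, and hence the same orbital integrals near $c_i$. Consequently:

(1) $\boldsymbol\delta\in D_\infty$ is stable if and only if $\boldsymbol\delta_i$ is stable. Both conditions mean $\boldsymbol\delta(V^0)=0$.

## 4. Endoscopic transfer

### 4.1 Transfer factors

Endoscopic data, auxiliary data and transfer factors over $F$ are defined as in [I], using the separable closure. The splitting of $\mathcal G'\to W_F$ and the existence of $\hat\xi_1$ follow as usual from $H^2(W_F,\hat T)=0$ for tori [Ra]. We choose $C_1$ split by an extension of degree prime to $p$, so that $\tilde G'_1$ satisfies (H). The groups lift to $R$, and the dual objects are transported by 1.2.

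On $\tilde G'$ we use the same $b$ and $\phi$ as on $\tilde G$. Up to an equivariant isogeny of degree prime to $p$, the torus of $G_1'$ is $\mathbb T'\times C_1$, and we add similar data on the second factor. The maps $S\to T'\leftarrow T_1'$ between corresponding tori then commute with $\psi$.

We always lift a semisimple element of $\tilde G_1'(F)$ so that its image in $\mathbb T'$ is exact for the full group $W^\theta$. The lift is then exact for $\tilde G'_1$, because $C_1\cap G'_{1,der}$ is finite étale. It is also exact for the Levi spaces and their endoscopic spaces, whose Weyl groups are smaller.

**Lemma.** *The transfer factor $\Delta_1$, normalised to be constant on one $R$-pair, is stationary. Let $(\epsilon_1,T_1')$ and $(\eta,S)$ be corresponding charts. There is a constant $C\neq0$ such that, for large $m$ and $i\gg0$,*
$$\Delta_1(\psi(x_1)\epsilon_1,\psi(x)\eta)=C\,\Delta_1(x_1\epsilon_1,x\eta)$$
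*whenever $x_1\in(T_1')_m$ and $x\in S_m$ have the same image in $T'$ and $x\eta$ is strongly regular.*

Proof. The bifactor of [I] 2.2 is a quotient of terms $\Delta_{II}$, times the inverse of a product $\langle(V,\boldsymbol\nu_1),(\hat V_1,\mathbf s)\rangle$ of the kind treated in 1.2. The pinnings, cochains and $a$-data that occur are points of smooth schemes over finite separable extensions, so they lift. The $\chi$-data are transported by 1.2. Lemma 1.2 now gives stationarity. Independence of the choices, and the usual identities, follow over $F$ from characteristic zero.

In fixed charts only $\boldsymbol\nu_1$ varies in the product, and it is multiplied by the image of $(x,x_1)$. By Lemma 1.2 the product is constant for large $m$.

The term $\Delta_{II}$ is a product of values $\chi_\alpha(y_\alpha)$, where $y_\alpha$ is a constant multiple of $N\alpha(\nu)\pm1$ or of $N\alpha(\nu)^2-1$. If $y_\alpha$ does not vanish at $\eta_\infty$, the factor is constant for large $m$. Otherwise $\alpha_{res}$ or $2\alpha_{res}$ is a root of $G_{\eta_\infty}$, hence of $G_\eta$ by 3.1(1). Then $y_\alpha$ is a constant multiple of $\alpha(x)^n-1$ with $p\nmid n$, and 3.2(2) applies. $\square$

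The function that glues two sets of auxiliary data ([I] 2.5) is also stationary. Indeed it transforms under a character given by a cocycle, and on regular pairs it is a ratio of transfer factors.

### 4.2 Transfer of functions

A function in $C^\infty_{c,\lambda_1}(\tilde G_1'(F))$ has the form $\int_{C_1(F)}\lambda_1(z)h(z\,\cdot)\,dz$ with $h$ compactly supported. We spread it by spreading $h$.

**Proposition.** *Every $f\in C_c^\infty(\tilde G(F))$ has a transfer $f'$. For any such $f'$, the function $f_i'$ is a transfer of $f_i$ for $i\gg0$.*

Proof. For strongly $\tilde G$-regular $\delta_1\in\tilde G_1'(F_i)$, let $\Phi(\delta_1)$ be the sum of orbital integrals of $f_i$, weighted by $\Delta_1$, that defines the transfer ([I] 2.4). The indices and ratios of measures in this sum do not depend on $i\gg0$, by 1.3 and 1.4.

Lift a semisimple element of $\tilde G_1'(F)$ as in 4.1, and let $c'$ be its image under the Steinberg map. Consider a chart $(\epsilon_1,T_1')$ at $c'$. Apply 1.4 to the class in $\tilde G$ that corresponds to one strongly $\tilde G$-regular $R$-point of the chart. The isogenies $S\to T'$ are bijective from $S_m$ to $T'_m$. So, by translation, the terms of $\Phi$ throughout the chart are indexed as in 3.4(1), possibly by the empty set. By Proposition 3.4 and Lemma 4.1, $\Phi$ is stationary and satisfies a recurrence as in Proposition 3.4(ii).

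Apply 3.5 to $(\tilde G_1',c')$, with strongly $\tilde G$-regular test points. For finite $i$, assertion (A) over $F_i$ gives $h^{(i)}\in V^1$ such that
$$\Phi=S^{\tilde G_1'}(\cdot,h^{(i)}_i)$$
near $c'_i$. By 3.4(3), this equality holds on $\Omega_m\cap\tilde G'_1(F_i)$, with $m$ independent of $i$. The values at the test points are eventually constant, so $h^{(i)}$ is eventually equal to a fixed $h$. By stationarity the equality also holds at $\infty$.

It remains to glue. By 1.4, $\delta_1$ is conjugate into one of finitely many twisted tori over $R$, and the maps $\tilde T'\to\mathfrak C$ are finite. Hence:

(1) up to conjugation and translation by $C_1$, the support of $\Phi$ lies in a compact subset of a finite union of twisted tori.

Let $\mathcal K$ be a compact open set containing the image of this subset under the Steinberg map, covered by finitely many of the neighbourhoods just found. Put $\beta=1_{\mathcal K}/\int_{C_1}1_{\mathcal K}(z\,\cdot)\,dz$. A partition of unity gives $h$ with $\beta\Phi=S^{\tilde G_1'}(\cdot,h_i)$ for $i\gg0$. Integrating over $C_1$ against $\lambda_1$ gives a transfer with the required property. Any other transfer has that property by 3.4(2). $\square$

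This proves (A).

### 4.3 Transfer of distributions

Let $\boldsymbol\delta\in D^{st}_{geom}(\mathbf M')$. Represent it by stable distributions on fibres of $\tilde M_1'$, lift these fibres as in 4.1, and spread by Proposition 3.3. By 3.5(1) we obtain stable distributions $\boldsymbol\delta_i$.

This construction respects changes of auxiliary data. Indeed the gluing functions are stationary, and the spreads of finitely many functions detect all the distributions concerned. Testing on the functions $h^j$ of 3.3 and using Proposition 4.2, we get
$$(1)\qquad\mathrm{transfer}(\boldsymbol\delta_i)=\mathrm{transfer}(\boldsymbol\delta)_i\quad\text{for }i\gg0.$$
If the corresponding fibre of $\tilde M(F)$ is empty, both sides are zero by 1.4.

**Proposition.** *Assertion (D) holds over $F$.*

Proof. Choose $n>0$ so that $I^n$ acts trivially on $\hat M$ and $\mathbf a$ is trivial on $I^n$. An endoscopic datum over any $F_i$, $i\gg0$, defines a homomorphism $I^n\to\pi_0(Z_{\hat M}(\tilde\zeta))$. The source is a pro-$p$ group and the target has order prime to $p$, so $\mathcal M'\supset I^n$. Thus the finite set of classes of elliptic data does not depend on $i\gg0$.

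Fix a fibre $\mathcal O_\infty\subset\tilde M(F)$, above $c_\infty$. Let $h$ be killed by all the transfers supported on it. We must show that $D_\infty$ kills $h$. By 3.5, the stable orbital integrals of each $h^{\mathbf M'}$ vanish near the inverse image of $c_\infty$. Cutting $h$ off near $c_\infty$, we may assume that they vanish everywhere.

Suppose that $h$ has a non-zero orbital integral at a strongly regular point, and lift that point to $\gamma\in\tilde M(R)$. Transfer is injective in characteristic zero ([I] 4.11). So for large finite $i$ there are an elliptic datum $\mathbf M'$ and a point $\delta_i$ corresponding to $\gamma_i$ with $S(\delta_i,h_i^{\mathbf M'})\ne0$.

Along a subsequence the datum is constant. As in 4.2(1), we may assume that $\delta_i$ converges. Then $\mathbf M'$ is relevant over $F$, and $S(\delta_\infty,h^{\mathbf M'})\ne0$ by stationarity. This is a contradiction. So $h$ is zero in $I(\tilde M(F),\omega)$, and $D_\infty$ kills it by 3.4. $\square$

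## 5. Weighted orbital integrals

### 5.1 Equisingular elements

Let $\tilde L\supset\tilde M$ and $\tilde P\in\mathcal P(\tilde M)$. For $\tilde G$-equisingular $\gamma\in\tilde M(F)$, the integral $J_{\tilde L}^{\tilde G}(\gamma,\omega,f)$ of [II] 1.2 is the orbital integral on $\tilde M$, at $\gamma$, of the function
$$y\mapsto|\det(1-ad_y\mid\mathfrak g/\mathfrak m)|^{1/2}\int_K\int_{U_P(F)}f(k^{-1}u^{-1}yuk)\,\omega(k)\,v_{\tilde L}^{\tilde G}(u)\,du\,dk.$$
Where the determinant is non-zero, $(y,u)\mapsto u^{-1}yu$ is an isomorphism onto the corresponding open subset of $\tilde P$. So, after cutting off near an equisingular fibre, this function lies in $C_c^\infty(\tilde M(F))$, and its formation commutes with spreading.

Let $\boldsymbol\gamma$ be an orbital integral on $\tilde M(F)$, with semisimple part $\eta$. Lift $\eta$ exactly for $\tilde G$, and put $A=A_{\tilde M}$. Proposition 3.3 for $\tilde M$ gives:

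(1) the function $a\mapsto J_{\tilde L}^{\tilde G}(a\boldsymbol\gamma_i,f_i)$ is well defined and stationary on the set of $a\in\underline A$ such that $a\eta$ is equisingular.

### 5.2 Singular elements

In characteristic zero, $J_{\tilde M}^{\tilde G}(\boldsymbol\gamma_i,f_i)$ is the limit, as $a\to1$, of
$$\Theta(a)=\sum_{\tilde L\in\mathcal L(\tilde M)}r_{\tilde M}^{\tilde L}(\gamma,a)\,J_{\tilde L}^{\tilde G}(a\boldsymbol\gamma_i,f_i);$$
see [A] and [II] 1.5. Since $p$ is odd, $r_{\tilde M}^{\tilde L}(\gamma,a)$ is, for $a$ near $1$, a polynomial in the numbers $\log|\alpha(a)-1|$, $\alpha\in\Sigma(A)$. The same is true of the variant with $B$, because the values of $B$ are units at $p$.

The coefficients of this polynomial are geometric ([II] 1.3, 1.4). They depend only on the root data with their Galois actions, on $B_\eta$, on the measure on $\mathcal A_{\tilde M}^{\tilde L}$, and on the weighted Dynkin diagram of the unipotent part. So they do not depend on $i\gg0$. We use the same polynomial over $F$.

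A *sector* is a set of $a\ne1$ near $1$ defined by $|\alpha(a)-1|\ge\varepsilon\,d(a)$ for all $\alpha\in\Sigma(A)$, where $\varepsilon>0$ and $d(a)$ is the distance to $1$.

**Proposition.** *Over $F$, $\Theta(a)$ has a limit $J_{\tilde M}^{\tilde G}(\boldsymbol\gamma,f)$ as $a\to1$ in any sector. It equals $J_{\tilde M}^{\tilde G}(\boldsymbol\gamma_i,f_i)$ for $i\gg0$. The same holds with $B$.*

Proof. Consider germs, at the point $1\in A(F)$ of $\underline A$, of functions on the set of $a$ in general position. Let $\mathcal F$ be the span of the germs of $a\mapsto J_{\tilde L}^{\tilde L'}(a\boldsymbol\gamma_i,h_i)$, for $\tilde M\subset\tilde L\subset\tilde L'$ and $h\in C_c^\infty(\tilde L'(F))$. We first show:

(1) $\mathcal F$ is finite-dimensional.

The germ is zero if $h$ vanishes on the fibre of $\eta$ in $\tilde L'$. If $h={}^gh'-\omega(g)^{-1}h'$, Arthur's formula for conjugation writes the germ as a sum of germs attached to proper Levi spaces of $\tilde L'$. The functions in that formula are integrals of $h'$ over $K\times U_Q$ against stationary weights, so their formation commutes with spreading. Thus, modulo smaller $\tilde L'$, the germ depends only on the class of $h$ in the finite-dimensional space $Q_\infty$. Induction gives (1).

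The torus $A$ is the identity component of the fixed points in $S$ of a subgroup of $\mathcal W_0$. So $\psi$ preserves $A_m$. It also preserves general position, by 3.2(2). We next show:

(2) $\mathcal F$ is stable under $\psi^*$.

For $a\in A_m$, the map $\psi_a(y)=\psi(a)^{-1}\psi(ay)$ is an equivariant homeomorphism of the unipotent set of $M_\eta$. It and its inverse depend continuously on $a$, and $\psi_1=\psi$. For a given test function $\varphi$ on $M_\eta$, compactness gives $\varphi_i\circ\psi_a=\varphi_i\circ\psi$ on that set, for large $m$ and $i\gg0$.

By 3.3, applied to $M_\eta$, finitely many $\varphi_i$ detect all $\omega$-equivariant unipotent distributions. Let $\mu$ be the orbital integral on $M_\eta$ of the unipotent part of $\gamma$, and $d$ the dimension of its orbit. Then $\psi_a$ multiplies $\mu$ by $q^d$, as $\psi$ does.

Up to a constant, $J_{\tilde L}^{\tilde L'}(a\boldsymbol\gamma_i,h_i)$ equals
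$$D^{\tilde L'}(a\eta)^{1/2}\int_{M_\eta(F_i)\backslash L'(F_i)}\mu\big(y\mapsto h_i(g^{-1}ay\eta g)\big)\,\omega(g)\,v_{\tilde L}^{\tilde L'}(g)\,dg.$$
Using 3.2(2) for the discriminant, we obtain
$$J_{\tilde L}^{\tilde L'}(a\boldsymbol\gamma_i,h_i\circ\psi)=q^{d+\dim L'_\eta-\dim M_\eta}\,J_{\tilde L}^{\tilde L'}(\psi(a)\boldsymbol\gamma_i,h_i),$$
which proves (2).

By 3.2(2), $\psi$ shifts each $\log|\alpha(a)-1|$ by $-2\log q$. Together with (1) and (2), this gives a monic polynomial $P$ such that $P(\psi^*)\Theta=0$ on $A_m$, for large $m$ and $i\gg0$.

Let $a$ be an $R$-point of $A_m$ with $a_\infty$ in general position. By 5.1(1), we have $\Theta(\psi^ka_i)=\Theta(\psi^ka_\infty)$ for $k<\deg P$ and $i\gg0$. By the recurrence, this holds for all $k$. Letting $k\to\infty$ gives
$$\lim_k\Theta(\psi^ka_\infty)=J_{\tilde M}^{\tilde G}(\boldsymbol\gamma_i,f_i)$$
for all large finite $i$. So the right side is eventually constant, and the left side does not depend on $a_\infty$.

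Near $1$, a sector is contained in $\bigcup_k\psi^k(C)$ for a compact set $C$ of elements in general position. The first $\deg P$ terms of the sequence $(\Theta(\psi^ka))_k$ are locally constant in $a\in C$. So only finitely many sequences occur, and the convergence is uniform. $\square$

### 5.3 Equivariant integrals

Let $\varphi^{\tilde L}$ represent $\phi_{\tilde L}(f)$ at $\tilde H_{\tilde L}(\eta)$. As in [II] 1.6, put
$$I_{\tilde M}^{\tilde G}(\boldsymbol\gamma,f)=J_{\tilde M}^{\tilde G}(\boldsymbol\gamma,f)-\sum_{\tilde L\in\mathcal L(\tilde M),\ \tilde L\ne\tilde G}I_{\tilde M}^{\tilde L}(\boldsymbol\gamma,\varphi^{\tilde L}).$$
By induction, Propositions 2.2 and 5.2 give
$$(1)\qquad I_{\tilde M}^{\tilde G}(\boldsymbol\gamma,f)=I_{\tilde M}^{\tilde G}(\boldsymbol\gamma_i,f_i)\quad\text{for }i\gg0,$$
and likewise with $B$. Hence the left side does not depend on $K$ or on the $\varphi^{\tilde L}$. By 3.4(2), it factors through $I(\tilde G(F),\omega)$. It depends only on the restriction of $f$ to one level set of $\tilde H_{\tilde G}$. So the definition and (1) extend to functions that transform under $\lambda_1$.

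### 5.4 Proof of Theorem 1

Only (B) and (C) remain. Suppose first that the triple is quasi-split with inner torsion. By definition,
$$S_{\tilde M}^{\tilde G}(\boldsymbol\delta,B,f)=I_{\tilde M}^{\tilde G}(\boldsymbol\delta,B,f)-\sum_{s\ne1}i_{\tilde M}(\tilde G,\tilde G'(s))\,S_{\mathbf M}^{\mathbf G'(s)}(\boldsymbol\delta,B,f^{\mathbf G'(s)}),$$
where $s$ runs through $Z(\hat M)^{\Gamma_F}/Z(\hat G)^{\Gamma_F}$. Only finitely many coefficients are non-zero, and they do not depend on $i\gg0$. The system $B$ enters only through the functions $B_\eta$ on the support of $\boldsymbol\delta$, which we transport by 3.1(1).

We prove (B) by induction on $\dim G_{SC}$, together with the equality
$$(1)\qquad S_{\tilde M}^{\tilde G}(\boldsymbol\delta,B,f)=S_{\tilde M}^{\tilde G}(\boldsymbol\delta_i,B,f_i)\quad\text{for }i\gg0,$$
for every exact lift of the support. By induction, the terms with $s\ne1$ are well defined. Equality (1) follows from 5.3(1), Proposition 4.2, and the inductive hypothesis for these terms.

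If $f$ is zero in $SI(\tilde G(F))$, then so is $f_i$, by 3.4(2). The distribution $\boldsymbol\delta_i$ is stable by 3.5(1). So the right side of (1) vanishes, by (B) over $F_i$. This proves (B).

Now let the triple be arbitrary. By exactness, the functions $B^{\tilde G}$ on the support of $\boldsymbol\delta_i$ do not depend on $i\gg0$. By (1) and Proposition 4.2, the left side of (C) for $(\boldsymbol\delta,f)$ equals the left side for $(\boldsymbol\delta_i,f_i)$, for $i\gg0$. By 4.3(1) and 5.3(1), the same is true of the right side. The two sides agree over $F_i$, so they agree over $F$. $\square$

## 6. Small characteristic

### 6.1 Proof of Theorem 2

Let $p$ be arbitrary, $\tilde G=G$ and $\mathbf a=1$. Paragraphs 1.1–1.3 and Section 2 do not use (H).

Let $\gamma\in G(R)$ be strongly regular, with centraliser $T$. Its class $G/T$ is a fibre of the Steinberg map, so it is closed. Lemma 1.4(i) holds for this class: the transporter is a $T$-torsor, it splits over a separable extension, and Lemma 1.3(ii) applies to every torus. So orbital integrals are stationary, as in 3.4.

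In the transfer factor, the only choice that may be inseparable is the lift to $G_{SC}$ of the cochain $u_{\mathcal E}(\sigma)\in G_{AD}$. This lift occurs in both components of $V$. So only the image of the cochain under the diagonal morphism $G_{AD}\to(G_{SC}\times G_{SC})/Z(G_{SC})$ is used. The proof in 4.1 then shows that $\Delta_1$ is well defined and stationary.

Stable orbital integrals and the sums $\Phi$ of 4.2 are stationary too. Indeed only the classes that meet the support of the function contribute. By compactness they come from finitely many $R$-points, and by 1.4(i) their conjugacy does not depend on $i\gg0$.

By 5.1 and the recursion of 5.3, near a strongly $G$-regular class $I_M^G(\cdot,f_i)$ is the orbital integral on $M$ of the spread of a test function. So the right side of (C) is stationary.

Let $f$ have strongly regular support. Modulo $C_1$, the function $\Phi$ is supported in a compact set of strongly regular points of the Steinberg base of $G_1'$. This group is quasi-split, so each such $F$-point comes from some $\delta_1\in G_1'(F)$ (a consequence of Steinberg's theorem; see [BS] 8.6 for imperfect fields). The characteristic function of a small neighbourhood of $\delta_1$ has a stationary, non-zero stable orbital integral there.

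Gluing as in 4.2, we get a transfer $f'$ with strongly regular support such that $f_i'$ is a transfer of $f_i$ for $i\gg0$. For functions with such support, 3.4(2) follows from stationarity and compactness alone. The induction of 5.4 therefore stays within this class of functions, and it proves (B) and (C). $\square$

### 6.2 The group $SL_p$

**Proposition.** *Assertion (D) is false for $\tilde M=\tilde G=SL_p$, $\mathbf a=1$, in characteristic $p$.*

Proof. The regular unipotent classes of $SL_p(F)$ are indexed by the infinite compact group $F^\times/F^{\times p}$, and $GL_p(F)$ permutes them transitively.

Their orbital integrals converge. Indeed, for $f\ge0$ they define a locally constant function on that group with values in $[0,\infty]$. Its integral is the regular unipotent orbital integral for $GL_p(F)$, which is a multiple of $\int_K\int_{U}f(k^{-1}uk)\,du\,dk<\infty$. Being attached to distinct orbits, they are linearly independent. So each of them generates an infinite-dimensional space under $GL_p(F)$.

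On the other hand, a transfer factor transforms under $G_{AD}(F)$ by a character ([I] 2.7 and stationarity). So every transfer of a distribution is an eigenvector of $GL_p(F)$. A finite sum of transfers thus generates a finite-dimensional space, and cannot be a regular unipotent orbital integral. $\square$
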